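\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\N{\mathbb{N}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\SW{\mathcal{SW}}
\newcommand\mm{\mathfrak{m}}
\newcommand\s{\mathfrak{s}}
\newcommand\id{\mathrm{id}}
\newcommand\nb{\operatorname{nb}}
\newcommand\hol{\operatorname{hol}}
\newcommand\ncl[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Exotic smooth structures cannot be recognized by an algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
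Several invariants that detect exotic smooth structures on four-manifolds, among them invariants from Heegaard Floer theory, are known to be algorithmically computable. We show that computable invariants cannot detect all exotic structures. We construct a closed symplectic four-manifold $X$ for which no algorithm, given a smooth four-manifold known to be homeomorphic to $X$, decides whether it is diffeomorphic to $X$. The problem remains unsolvable for inputs that are symplectic and smoothly $s$-cobordant to $X$. The fundamental group of $X$ is residually finite, so its word problem is solvable.
\end{abstract}

\maketitle

\section{Introduction}

The Seiberg--Witten invariants, and the cobordism maps in the Heegaard Floer theory of Ozsv\'ath and Szab\'o \cite{OS}, can tell apart smooth four-manifolds that are homeomorphic. Both were defined by counting solutions of partial differential equations, and much work has gone into replacing these counts by algorithms. Sarkar and Wang \cite{SarkarWang} did this for the hat Heegaard Floer groups of three-manifolds. Lipshitz, Manolescu and Wang \cite{LMW} did it for the ranks of the hat cobordism maps, under a hypothesis on first homology, and pointed out that these maps distinguish the nucleus of the $K3$ surface from its logarithmic transforms. Manolescu, Ozsv\'ath and Thurston \cite{MOT} then gave an algorithm for the mod $2$ Ozsv\'ath--Szab\'o invariants of closed four-manifolds.

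One may ask whether this program can be completed. Given two smooth structures on the same topological four-manifold, can one always decide whether they are diffeomorphic? Markov's theorem \cite{Markov} and its smooth versions \cite{BHP,FHK} show that four-manifolds in general cannot be classified by an algorithm. These results were recently sharpened in \cite{KLR}, and the preprint \cite{TwoRel} shows that no closed triangulated four-manifold can be recognized up to homeomorphism. In arguments of Markov's type, however, the manifolds that fail to be diffeomorphic have different fundamental groups. They are not homeomorphic, so such arguments say nothing about exotic structures.

In this paper we answer the question in the negative. Our main result, Theorem~\ref{thm:main}, is that \emph{there is a closed smooth four-manifold $X$ such that no algorithm, given a smooth four-manifold homeomorphic to $X$, decides whether it is diffeomorphic to $X$.} All the manifolds in the proof are symplectic and smoothly $s$-cobordant to $X$, and their fundamental group has solvable word problem. It follows that for any computable list of invariants, infinitely many exotic copies of $X$ have the same invariants as $X$ (Corollary~\ref{cor:invisible}). This applies to all numerical invariants that can be extracted from the algorithms above, for $X$ and all of its finite covers, and to any computable invariants found in the future.

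The phenomenon occurs only in dimension four. A closed topological manifold of any other dimension has finitely many PL structures up to PL homeomorphism; see \cite{KS} for dimensions at least five. Given a PL manifold homeomorphic to it, one can therefore identify the PL structure by searching for a sequence of Pachner moves \cite{Pachner} to each of finitely many models.

In outline, the proof runs as follows. We start from a surface bundle over a surface whose holonomy group $H$ is built from a finitely presented group. After two fiber sums, we perform knot surgery on two tori, specified by curves $\gamma$ and $\delta$ in the fiber. This gives a manifold $X(\gamma,\delta)$. We use a slice knot, so that the homeomorphism type does not depend on the curves. Dragging a handle of the base around a loop shows that the diffeomorphism type depends only on the $H$-orbits of the curves. In the other direction, the Seiberg--Witten invariants of the finite covers of $X(\gamma,\delta)$ remember the orders of the curves in finite quotients of the fundamental group. Finally, we arrange that no algorithm separates the curves in the orbit of a fixed curve $c$ from those whose order differs from that of $c$ in some finite quotient.

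The ingredients have a history. The group $H$ is a Mihailova subgroup \cite{Mihailova}. Unsolvable orbit problems underlie Miller's free-by-free groups with unsolvable conjugacy problem \cite{Miller,BMV}, and Liberman and Teicher \cite{LT} used Mihailova subgroups to show that Hurwitz equivalence is undecidable. Undecidability for finite quotients goes back to Gurevich \cite{Gurevich} and Slobodskoi \cite{Slobodskoi}. The cut-and-paste operations are those of Gompf \cite{Gompf} and Fintushel--Stern \cite{FSknots}, and the idea of distinguishing smooth structures by the Seiberg--Witten invariants of covers appears in \cite{FScovers}.

We stress that $X$ is not simply connected. The proof needs infinitely many finite covers, and it does not decide whether simply connected smooth four-manifolds can be classified by an algorithm.

Section~\ref{sec:curves} constructs the group $H$ and the curves. In Section~\ref{sec:family} we build the manifolds $X(\gamma,\delta)$ and find the homeomorphisms and diffeomorphisms between them. Section~\ref{sec:distinguish} defines the invariant that tells them apart and proves the main theorem. Section~\ref{sec:example} works through the construction for the group of order two.

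Manifolds are smooth, connected and oriented unless we say otherwise. A closed smooth four-manifold is given to an algorithm by a triangulation compatible with its smooth structure. In dimension four, two such triangulations are PL homeomorphic if and only if the manifolds are diffeomorphic.

\section{Orbits of curves and finite quotients}
\label{sec:curves}

Here we encode an unsolvable problem in the action of a group of diffeomorphisms on the curves of a surface.

\subsection{Preliminaries}

Fix disjoint recursively enumerable sets $\cA,\cB\subset\N$ that are \emph{recursively inseparable}: no recursive set contains $\cA$ and is disjoint from $\cB$. For example, let $\cA$ and $\cB$ be the sets of $k$ for which the $k$th Turing machine, on input $k$, halts with output $0$ and $1$, respectively.

For a unital ring $R$, the Steinberg group $\mathrm{St}_4(R)$ has generators $y_{ij}(u)$, where $u\in R$ and $i\ne j$ lie in $\{1,2,3,4\}$. Its relations are
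\begin{gather*}
y_{ij}(u)y_{ij}(v)=y_{ij}(u+v),\qquad [y_{ij}(u),y_{jl}(v)]=y_{il}(uv)\quad (i\neq l),\\
[y_{ij}(u),y_{hl}(v)]=1\quad (j\neq h,\ i\neq l).
\end{gather*}
It maps to $GL_4(R)$ by sending the generators to elementary matrices. Krsti\'c and McCool \cite{KM} proved that $\mathrm{St}_4(R)$ is a finitely presented group whenever $R$ is a finitely presented ring.

The next statement is a form of Slobodskoi's theorem \cite{Slobodskoi}. We include a proof of the version that we need.

\begin{prop}\label{prop:words}
There are a finitely presented group $G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$ and a computable sequence of words $w_k$ in its generators such that:
\begin{enumerate}
\item[(a)] if $k\in\cA$, then $w_k=1$ in $G$;
\item[(b)] if $k\in\cB$, then $w_k$ has nontrivial image in some finite quotient of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
A two-counter machine has states $q_0,\dots,q_N$ and configurations $(q_i,a,b)$, with $a,b\geq0$. We take $q_0$ and $q_1$ to be the halting states. Each other state carries one of the four instructions in the table below. By Minsky's theorem \cite{Minsky}, there is such a machine which, started at $(q_2,2^k,0)$, halts in state $q_0$ if $k\in\cA$ and in state $q_1$ if $k\in\cB$.

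Represent $(q_i,a,b)$ by the word $\ell s^aq_it^be$. Let $R$ be the unital ring generated by the letters $q_0,\dots,q_N,s,t,\ell,e,z$, with the following relations: $z$ commutes with every letter, $q_0=0$, and each non-halting state $q_i$ contributes the relations in the row of its instruction.
\begin{center}
\begin{tabular}{l|l}
Instruction & Relations\\ \hline
increase $a$ and go to $q_j$ & $q_i=zsq_j$\\
increase $b$ and go to $q_j$ & $q_i=zq_jt$\\
if $a=0$ go to $q_j$; otherwise decrease $a$ and go to $q_{j'}$ & $\ell q_i=z\ell q_j,\quad sq_i=zq_{j'}$\\
if $b=0$ go to $q_j$; otherwise decrease $b$ and go to $q_{j'}$ & $q_ie=zq_je,\quad q_it=zq_{j'}$
\end{tabular}
\end{center}
Put $u_k=\ell s^{2^k}q_2e$. In $R$, each configuration equals $z$ times its successor. Hence $u_k=0$ for $k\in\cA$.

Suppose $k\in\cB$, and that the machine halts after $M$ steps in the configuration $\xi$. Consider the words with the following property: for some $0\le i\le M$, the word contains $z$ exactly $i$ times, and deleting the $z$'s leaves a configuration that reaches $\xi$ in exactly $M-i$ steps. Let $\mathcal W$ be the set of these words. It contains $u_k$. It is finite, since a step changes each counter by at most one. None of its words contains $q_0$.

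The set $\mathcal W$ is preserved by moving $z$ past another letter. It is also preserved by applying a relation from the table, in either direction. Indeed, applying one from left to right adds a $z$ and replaces the configuration by its successor. Applying one from right to left removes a $z$ and replaces the configuration by a predecessor.

Consider the additive map from the free ring to $\Z/2$ that is $1$ on the words in $\mathcal W$ and $0$ on all other words. By the previous two paragraphs, it vanishes on the ideal generated by the relations of $R$, by $2$, and by all sufficiently long words. The quotient of the free ring by this ideal is a finite quotient $\bar R$ of $R$, in which $u_k\neq0$.

Now take $G=\mathrm{St}_4(R)$ and $w_k=y_{12}(u_k)$. The finitely many elements $y_{ij}(u)$, with $u$ a letter, are given by fixed words in the generators of $G$. Using the commutator relation repeatedly, we can compute a word for $w_k$ from these. If $k\in\cA$, then $w_k=y_{12}(0)=1$. If $k\in\cB$, then $w_k$ is nontrivial in the finite group $GL_4(\bar R)$.
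\end{proof}

\subsection{A group acting on a surface}
\label{sec:surface}

Let $F$ be the free group on $x_1,\dots,x_n$, and put $d=n+m$. Let $H\subset F\times F$ be the subgroup generated by the $d$ elements
\[
(x_1,x_1),\dots,(x_n,x_n),\ (r_1,1),\dots,(r_m,1),
\]
which we call $h_1,\dots,h_d$. If $(u,v)\in H$, then $u=v$ in $G$. Conversely, if $w=1$ in $G$ then $(w,1)\in H$, because $w$ is a product of conjugates of the $r_j^{\pm1}$ and $(u,u)(r_j,1)(u,u)^{-1}=(ur_ju^{-1},1)$.

Take a three-dimensional handlebody $V$ of genus $n+1$, with $\pi_1(V)=F*\langle p\rangle$. Let $L$ be the complement of an open disk in $\partial V$, with a basepoint $*$ on $\partial L$. Sliding one foot of the handle $p$ over the handle $x_i$ gives a diffeomorphism $f_i$ of $L$, equal to the identity near $\partial L$. It extends over $V$, where it induces the automorphism that sends $p$ to $px_i$ and fixes $F$.

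Let $J\subset\partial L$ be an interval with endpoint $*$, and let $\Sigma_1$ be the union of $L$ and its mirror image $L'$ along $J$. Cap off $\Sigma_1$ by a one-holed torus $\Sigma_0$. The result is a closed surface $\Sigma$ of genus $2n+3$. We use primes for the mirror images of objects in $L$ and $V$. The inclusions $L\subset V$ and $L'\subset V'$ give a homomorphism
\[
\theta:\pi_1(\Sigma,*)\longrightarrow \Phi=F*\langle p\rangle*F'*\langle p'\rangle
\]
that is trivial on $\pi_1(\Sigma_0)$. It is well defined because $\partial L$ and $\partial L'$ bound disks in the handlebodies.

Fix an area form on $\Sigma$. By Moser's theorem we may assume that the $f_i$ and $f_i'$, extended by the identity, preserve it. The $f_i$ commute with the $f_j'$, since their supports are disjoint. We obtain a homomorphism $f$ from $F\times F$ to the group of area-preserving diffeomorphisms of $\Sigma$ that are the identity on $\Sigma_0$. By construction,
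\begin{equation}\label{eq:tau}
\theta\circ f(u,v)_*=\tau(u,v)\circ\theta,
\end{equation}
where the automorphism $\tau(u,v)$ of $\Phi$ fixes $F$ and $F'$, and sends $p\mapsto pu$ and $p'\mapsto p'v'$.

By a \emph{curve} we will mean an oriented, non-separating simple closed curve in the interior of $\Sigma_1$. Choose a simple arc in $L$, with endpoints on $J$, that represents $p$. Its double is a simple closed curve $c$ such that $\theta(c)$ is conjugate to $pp'^{-1}$. This element is nonzero in the abelianization of $\Phi$, so $c$ is non-separating. Define
\[
\gamma_k=f(w_k,1)(c).
\]
By \eqref{eq:tau}, the element $\theta(\gamma_k)$ is conjugate to $pw_kp'^{-1}$. We let $H$ act on $\pi_1(\Sigma,*)$ through $f$.

\begin{lemma}\label{lem:curves}
\textup{(a)} If $k\in\cA$, then $\gamma_k=f(h)(c)$ for some $h\in H$.

\textup{(b)} If $k\in\cB$, then there is a homomorphism from $\pi_1(\Sigma)\rtimes H$ to a finite group that is trivial on $\pi_1(\Sigma_0)$ and on $c$, and nontrivial on $\gamma_k$.
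\end{lemma}

\begin{proof}
For (a), take $h=(w_k,1)$.

For (b), choose a homomorphism $\psi$ from $F$ to a finite group $Q_0$ that factors through $G$ and has $\psi(w_k)\ne1$. Let $D$ be the group of all functions $Q_0\to Q_0$ under pointwise multiplication. We regard $Q_0$ as the subgroup of constant functions, and write $\iota\in D$ for the identity function. The group $Q_0$ acts on $D$ by $(q\cdot g)(y)=g(yq)$. This action fixes the constants, and $q\cdot\iota=\iota q$.

Define $\bar\theta:\Phi\to D$ by sending $x_i$ and $x_i'$ to $\psi(x_i)$, and sending $p$ and $p'$ to $\iota$. For $h=(u,v)\in H$, put $\chi(h)=\psi(u)=\psi(v)$. Checking on the generators of $\Phi$ shows that
\[
\bar\theta\circ\tau(h)=\chi(h)\cdot\bar\theta.
\]
Together with \eqref{eq:tau}, this says that $\bar\theta\circ\theta$ and $\chi$ define a homomorphism $\pi_1(\Sigma)\rtimes H\to D\rtimes Q_0$. It is trivial on $\pi_1(\Sigma_0)$. It sends $c$ to $\iota\iota^{-1}=1$, and sends $\gamma_k$ to a conjugate of $\iota\,\psi(w_k)\,\iota^{-1}\neq1$.
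\end{proof}

\section{A family of smooth structures}
\label{sec:family}

We now associate a closed four-manifold $X(\gamma,\delta)$ to each pair of curves. After giving the construction, we determine its homeomorphism type, and then find diffeomorphisms that change the curves.

\subsection{The construction}

\subsection*{Step 1. A surface bundle}

Let $S=S'\cup P$ be a closed surface of genus $d+2$, where $S'$ and $P$ have genus $d$ and $2$, respectively, and meet along their common boundary circle. Choose disjoint one-holed tori $P_1,P_2$ in the interior of $P$. In each $P_i$, choose simple closed curves $a_i$ and $b_i$ meeting once.

Let $\alpha_1,\beta_1,\dots,\alpha_d,\beta_d$ be standard generators of $\pi_1(S')$. Define $\hol:\pi_1(S)\to H$ by sending $\alpha_j$ to $h_j$, and sending the $\beta_j$ and all of $\pi_1(P)$ to $1$. Let
\[
Z=(\Sigma\times\widetilde S)/\pi_1(S)
\]
be the flat $\Sigma$-bundle over $S$ with holonomy $f\circ\hol$. The holonomy over $P$ is trivial, and we fix a flat trivialization $\Sigma\times P$ there. Since the holonomy fixes $*$, we have $\pi_1(Z)=\pi_1(\Sigma)\rtimes\pi_1(S)$.

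\subsection*{Step 2. Two fiber sums}

Choose a non-separating simple closed curve $o$ in the interior of $\Sigma_0$, and put $O_i=o\times a_i\subset\Sigma\times P_i$. Let $X_0$ be the fiber sum of $Z$ with two copies of the rational elliptic surface $E(1)$, one along $O_1$ and one along $O_2$.

The complement of a regular fiber in $E(1)$ is simply connected. So by van Kampen's theorem, each sum kills the image of $\pi_1(O_i)$, and nothing else. The holonomy fixes $o$, and it is trivial on the $a_i$. Therefore
\begin{equation}\label{eq:pi1}
\pi_1(X_0)\cong \bigl(\pi_1(\Sigma)/\ncl{o}\bigr)\rtimes\bigl(\pi_1(S)/\ncl{a_1,a_2}\bigr).
\end{equation}
Each of the two factors is a free product of a surface group and a free group of finite rank, so it is finitely generated and residually finite. By Mal'cev's theorem on split extensions, $\pi_1(X_0)$ is residually finite.

\subsection*{Step 3. Two knot surgeries}

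Let $K$ be the connected sum of two figure-eight knots. It is fibered. It is also slice, since the figure-eight knot is isotopic to its reversed mirror image. Its Alexander polynomial is
\[
\Delta_K(t)=(t-3+t^{-1})^2.
\]
Write $E_K$ for its exterior, and $E_U=S^1\times D^2$ for the exterior of the unknot. We identify $\partial E_K$ with $\partial E_U$ by matching the meridians $\mu$ and the longitudes $\lambda$. Thus $\mu=S^1\times\{\mathrm{pt}\}$ and $\lambda=\{\mathrm{pt}\}\times\partial D^2$.

Suppose $T$ is a torus in a four-manifold $M$, with a parametrized neighborhood $\nb(T)=S^1\times E_U$. \emph{Knot surgery} \cite{FSknots} replaces this neighborhood by $S^1\times E_K$. We denote the result by $M_K$. There is a degree one map $E_K\to E_U$ that is the identity on the boundary and an isomorphism on homology. It induces a \emph{collapse map} $M_K\to M$, which is an isomorphism on homology by the Mayer--Vietoris sequence.

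Given curves $\gamma$ and $\delta$, consider the tori
\[
T_1=\gamma\times a_1,\qquad T_2=\delta\times a_2.
\]
They lie in $\Sigma_1\times P$, so they miss the $O_i$ and can be viewed in $X_0$. Give them the product framings, with the first circle factor of $S^1\times E_U$ parallel to $\gamma$ or $\delta$, and with $\mu$ parallel to $a_i$. We define $X(\gamma,\delta)$ to be the result of knot surgery on $X_0$ along both $T_1$ and $T_2$.

\subsection{Properties common to the whole family}

\begin{lemma}\label{lem:homeo}
The collapse map $X(\gamma,\delta)\to X_0$ is an isomorphism on fundamental groups. Moreover, $X(\gamma,\delta)$ is homeomorphic to $X_0$, and smoothly $s$-cobordant to it.
\end{lemma}

\begin{proof}
Let $C$ be the exterior of a smooth concordance from $K$ to the unknot. This is a cobordism from $E_K$ to $E_U$ which is a product on the boundary, and $H_*(C,E_K)=H_*(C,E_U)=0$.

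We begin with a general remark. Let $M^\circ$ be the exterior of a torus $T\subset M$ as in Step 3, and suppose that $\mu$ is null-homotopic in $M^\circ$. Consider the three spaces
\[
M,\qquad M_K,\qquad W=(M^\circ\times[0,1])\cup(S^1\times C).
\]
The fundamental groups of $E_U$, $E_K$ and $C$ are normally generated by $\mu$, so they map trivially into the respective spaces. By van Kampen's theorem, the three spaces all have fundamental group $\pi_1(M^\circ)/\ncl{\lambda}$. The collapse map, and the inclusions of $M$ and $M_K$ in $W$, respect these identifications.

Now choose an embedded arc in $\Sigma$ from $\gamma$ to $o$, with interior disjoint from both. Let $R\subset\Sigma$ be a regular neighborhood of the union of $\gamma$, $o$ and this arc, and let $A\subset P_1$ be an annular neighborhood of $a_1$. Let $N_1\subset X_0$ be the fiber sum of $R\times A$ with $E(1)$ along $O_1$. It contains $T_1$ in its interior. The sum kills $o$ and $a_1$, so $\pi_1(N_1)\cong\Z$, generated by $\gamma$.

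The product of the arc with $a_1$ gives a homotopy, in the exterior of $T_1$, from $\mu$ to a loop in the simply connected piece $E(1)\setminus\nb(\text{fiber})$. Hence $\mu$ is null-homotopic in the exterior of $T_1$ in $N_1$. We define $N_2\supset T_2$ in the same way. It is disjoint from $N_1$. Applying the general remark to $T_1$ and then to $T_2$ proves the first claim.

Next apply the remark with $M=N_i$. We get a cobordism $W$ from $(N_i)_K$ to $N_i$ which is a product on the boundary, and both inclusions are isomorphisms on $\pi_1\cong\Z$. In the universal cover of $W$, the preimage of $S^1\times C$ is $\mathbb R\times C$. By excision, the homology of the universal cover relative to the preimage of either end is $H_*(C,E_K)$ or $H_*(C,E_U)$, which vanishes. Thus $W$ is an $h$-cobordism. It is an $s$-cobordism, since $\mathrm{Wh}(\Z)=0$.

The topological $s$-cobordism theorem holds for five-dimensional cobordisms with fundamental group $\Z$ \cite[Theorem 7.1A]{FQ}. So $W$ is homeomorphic to a product, by a homeomorphism extending the product structure on the boundary. Doing this for $i=1,2$, and extending by the product cobordism outside $N_1\cup N_2$, gives the remaining claims.
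\end{proof}

From now on we identify $\pi_1(X(\gamma,\delta))$ with $\pi_1(X_0)$ by the collapse map.

\begin{lemma}\label{lem:symp}
The manifolds $X_0$ and $X(\gamma,\delta)$ admit symplectic structures, and have $b_2^+\geq2$ and signature $-16$. The classes of $T_1$ and $T_2$ are nonzero in $H_2(X_0;\Q)$.
\end{lemma}

\begin{proof}
Choose simple closed curves $\gamma^*,\delta^*\subset\Sigma_1$ and $o^*\subset\Sigma_0$ that meet $\gamma$, $\delta$ and $o$ once, respectively. The four disjoint tori $T_1,T_2,O_1,O_2\subset Z$ have dual tori
\[
\gamma^*\times b_1,\qquad \delta^*\times b_2,\qquad o^*\times b_1,\qquad o^*\times b_2,
\]
each of which meets its partner once and misses the other three. So the four classes are linearly independent in $H_2(Z;\Q)$. The $T_i$ and their duals survive in $X_0$, where they span two orthogonal hyperbolic planes. This shows that $[T_i]\neq0$ and $b_2^+\geq2$.

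The holonomy preserves area, so the sum of area forms on $\Sigma$ and $S$ descends to a symplectic form on $Z$. The four tori are Lagrangian for this form. Since their classes are independent, the form can be perturbed so that all four become symplectic, with any chosen orientations \cite[Lemma 1.6]{Gompf}. As $K$ is fibered, knot surgery is a fiber sum with the symplectic manifold $S^1\times S^3_0(K)$ along a symplectic torus \cite{FSknots}. Hence $X_0$ and $X(\gamma,\delta)$ are symplectic sums, and are symplectic by \cite{Gompf}.

Finally, $\hol$ factors through the fundamental group of a handlebody bounded by $S$. So $Z$ bounds a five-manifold and has signature zero. Each copy of $E(1)$ contributes $-8$, and knot surgery does not change the signature.
\end{proof}

\subsection{Changing the curves}

\begin{lemma}\label{lem:move}
For any $h,h'\in H$, the manifold $X\bigl(f(h)(\gamma),f(h')(\delta)\bigr)$ is diffeomorphic to $X(\gamma,\delta)$.
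\end{lemma}

\begin{proof}
We first construct, for each $j$, a diffeomorphism of $Z$ that equals $f(h_j)\times\id$ on $\Sigma\times P_1$ and the identity on $\Sigma\times P_2$.

Let $\bar S$ be the surface obtained from $S$ by replacing $P_1$ with a disk $B$. Since the holonomy over $P_1$ is trivial, there is a flat bundle $\bar Z\to\bar S$ that agrees with $Z$ over $S\setminus P_1$ and is trivialized over $B$. Choose a loop in $\bar S\setminus P_2$, based in $B$, along which parallel transport is $f(h_j)$. A loop that runs through $P$ to $S'$, goes around $\alpha_j$ in the appropriate direction, and returns, has this property.

There is an ambient isotopy of $\bar S$, stationary on $P_2$, that drags $B$ around this loop and brings it back pointwise to its initial position. Lift it to an isotopy of $\bar Z$ by parallel transport. The final diffeomorphism equals $f(h_j)\times\id$ on $\Sigma\times B$, and the identity on $\Sigma\times P_2$. Restrict it to the complement of the interior of $\Sigma\times B$, and extend it by $f(h_j)\times\id$ over $\Sigma\times P_1$. This is the required diffeomorphism of $Z$.

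The same construction works with $P_1$ and $P_2$ exchanged. By composing these maps and their inverses, we get a diffeomorphism of $Z$ that equals $f(h)\times\id$ on $\Sigma\times P_1$ and $f(h')\times\id$ on $\Sigma\times P_2$. It is the identity on $\Sigma_0\times P_i$, so it induces a diffeomorphism of $X_0$. This takes the framed tori $\gamma\times a_1$ and $\delta\times a_2$ to the framed tori $f(h)(\gamma)\times a_1$ and $f(h')(\delta)\times a_2$, respecting the circle factors. It therefore induces a diffeomorphism between the surgered manifolds.
\end{proof}

\begin{lemma}\label{lem:computable}
There is an algorithm that, given $u,v\in F$, produces a triangulation of the manifold $X\bigl(f(u,1)(c),f(v,1)(c)\bigr)$.
\end{lemma}

\begin{proof}
Let $Y_i(\gamma)$ be the result of performing, on $\Sigma\times P_i$, the fiber sum along $O_i$ and the knot surgery along $\gamma\times a_i$. Its boundary is $\Sigma\times S^1$. If $g$ is in the image of $f$, then $g\times\id$ induces a diffeomorphism $Y_i(c)\to Y_i(g(c))$. So the manifold in the statement is made of three fixed pieces: $Y_1(c)$, $Y_2(c)$, and the part of $Z$ over $S\setminus\operatorname{int}(P_1\cup P_2)$. The gluing maps are $f(u,1)\times\id$ and $f(v,1)\times\id$.

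Fix a smooth triangulation of $\Sigma\times S^1$, and extend it over the three pieces. For each of the $2n$ diffeomorphisms $f_i^{\pm1}\times\id$, fix a smooth triangulation of its mapping cylinder that restricts to the given triangulation at both ends. This is a finite amount of data, which we build into the algorithm. Given $u$ and $v$, the algorithm inserts between the pieces the two stacks of mapping cylinders that spell these words.
\end{proof}

\section{Distinguishing the smooth structures}
\label{sec:distinguish}

It remains to show that the manifolds $X(\gamma,\delta)$ are not all diffeomorphic when the curves are separated by a finite quotient. A diffeomorphism might permute the finite covers in an unknown way, so we use an invariant that sums over all covers with a given deck group.

\subsection{The Seiberg--Witten polynomial}

Let $M$ be a closed four-manifold with $b_2^+(M)>1$, and put $\Gamma=H^2(M;\Z)/\mathit{torsion}$. The integer-valued Seiberg--Witten invariants define an element
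\[
\SW_M=\sum_{\s\in\operatorname{Spin}^c(M)}SW_M(\s)\,e^{c_1(\s)}\ \in\ \Z[\Gamma].
\]
Up to an overall sign, it is preserved by orientation-preserving diffeomorphisms. We use two facts about it.

\begin{enumerate}
\item[(SW1)] If $M$ has a symplectic form $\omega$, then $\SW_M\ne0$. Indeed, by Taubes \cite{Taubes1,Taubes2}, the canonical $\operatorname{Spin}^c$ structure has invariant $\pm1$, and no other $\operatorname{Spin}^c$ structure with nonzero invariant has the same value of $c_1(\s)\cdot[\omega]$.
\item[(SW2)] If $M_K$ is obtained by knot surgery along a torus $T$ with $[T]\neq0$ in $H_2(M;\Q)$, then
\[
\SW_{M_K}=\pm\,\SW_M\cdot\Delta_K\bigl(e^{2\,\mathrm{PD}[T]}\bigr),
\]
where the cohomology groups are identified by the collapse map.
\end{enumerate}

Formula (SW2) is due to Fintushel and Stern \cite{FSknots}, in the simply connected case. In the generality stated here, it follows by applying Taubes's gluing theorem along essential three-tori \cite[Theorem 1.1]{Taubes3} to both $M$ and $M_K$, and using the computation by Meng and Taubes \cite{MT} of the invariants of $S^1\times E_U$ and $S^1\times E_K$.

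\subsection{An invariant from finite covers}

For a free abelian group $\Gamma$ of finite rank and a nonzero element $g\in\Z[\Gamma]$, the logarithmic Mahler measure is the real number
\[
\mm(g)=\int_{\operatorname{Hom}(\Gamma,S^1)}\log|g|,
\]
where we integrate with respect to the Haar probability measure. It is unchanged by signs and by isomorphisms of $\Gamma$, and $\mm(gg')=\mm(g)+\mm(g')$. If $u\in\Gamma$ is nonzero, then evaluation at $u$ pushes the Haar measure forward to the Haar measure on $S^1$. So by Jensen's formula,
\begin{equation}\label{eq:kappa}
\mm\bigl(\Delta_K(e^{u})\bigr)=\kappa,\qquad\text{where}\quad \kappa=2\log\frac{3+\sqrt5}{2}>0.
\end{equation}

Let $M$ be a closed four-manifold that admits a symplectic structure and has $b_2^+>1$. Its finite covers have the same two properties. For a finite group $Q$ and a surjection $\rho:\pi_1(M)\to Q$, let $M_\rho$ be the corresponding regular cover. By (SW1), we can define
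\[
I_Q(M)=\sum_{\rho:\,\pi_1(M)\twoheadrightarrow Q}\mm\bigl(\SW_{M_\rho}\bigr)^2.
\]
This is a finite sum, and an invariant of the oriented diffeomorphism type of $M$.

A curve $\gamma$, placed in any fiber over $P$, determines a conjugacy class in $\pi_1(X_0)$. For a surjection $\rho:\pi_1(X_0)\to Q$, we set
\[
\nu_\rho(\gamma)=\frac{|Q|}{\text{order of }\rho(\gamma)}.
\]

\begin{lemma}\label{lem:cover}
For every surjection $\rho:\pi_1(X_0)\to Q$ onto a finite group,
\[
\mm\bigl(\SW_{X(\gamma,\delta)_\rho}\bigr)=\mm\bigl(\SW_{(X_0)_\rho}\bigr)+\kappa\bigl(\nu_\rho(\gamma)+\nu_\rho(\delta)\bigr).
\]
\end{lemma}

\begin{proof}
The cover $X(\gamma,\delta)_\rho$ is the pullback of $(X_0)_\rho$ by the collapse map. Since $a_1$ is null-homotopic in $X_0$, the preimage in $(X_0)_\rho$ of $\nb(T_1)=S^1\times E_U$ has $\nu_\rho(\gamma)$ components. Each is a copy of $S^1\times E_U$, and the covering map unwraps only the first factor. The pullback replaces each of them by $S^1\times E_K$. The same holds for $T_2$. Thus $X(\gamma,\delta)_\rho$ is obtained from $(X_0)_\rho$ by knot surgery, with the same knot $K$, along $\nu_\rho(\gamma)+\nu_\rho(\delta)$ disjoint tori.

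Each of these tori projects to a positive multiple of $[T_1]$ or $[T_2]$. By Lemma~\ref{lem:symp}, its rational homology class is therefore nonzero. This remains true after surgery on any of the other tori, because collapse maps are isomorphisms on homology. We can now apply (SW2) once for each torus, and the result follows from \eqref{eq:kappa}.
\end{proof}

\begin{prop}\label{prop:convex}
For any curves $\gamma,\delta$ and any finite group $Q$,
\[
I_Q\bigl(X(\gamma,\gamma)\bigr)+I_Q\bigl(X(\delta,\delta)\bigr)-2I_Q\bigl(X(\gamma,\delta)\bigr)
=2\kappa^2\sum_{\rho:\,\pi_1(X_0)\twoheadrightarrow Q}\bigl(\nu_\rho(\gamma)-\nu_\rho(\delta)\bigr)^2.
\]
In particular, if $\gamma$ and $\delta$ have different orders in some finite quotient of $\pi_1(X_0)$, then the three manifolds are not all diffeomorphic.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:homeo}, all three invariants are sums over the same set of surjections. Fix one of them, $\rho$, and let $x$ and $y$ be the Mahler measures for the covers of $X(\gamma,\gamma)$ and $X(\delta,\delta)$. By Lemma~\ref{lem:cover}, the measure for the cover of $X(\gamma,\delta)$ is $(x+y)/2$, and $x-y=2\kappa(\nu_\rho(\gamma)-\nu_\rho(\delta))$. The formula follows by summing the identity
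\[
x^2+y^2-2\Bigl(\frac{x+y}{2}\Bigr)^2=\frac{(x-y)^2}{2}
\]
over $\rho$.

The three manifolds have signature $-16$, so any diffeomorphism between them preserves orientation. If they were all diffeomorphic, the left side would vanish for every $Q$, and so would each term on the right.
\end{proof}

\subsection{Putting the pieces together}

With $c$ and $\gamma_k$ as in Section~\ref{sec:surface}, define
\[
X=X(c,c),\qquad M_{2k}=X(c,\gamma_k),\qquad M_{2k+1}=X(\gamma_k,\gamma_k).
\]

\begin{theorem}\label{thm:main}
There are a closed symplectic four-manifold $X$, with residually finite fundamental group, and a computable sequence of triangulated closed four-manifolds $M_j$ such that:
\begin{enumerate}
\item[(a)] every $M_j$ admits a symplectic structure, is homeomorphic to $X$, and is smoothly $s$-cobordant to $X$;
\item[(b)] the set of $j$ for which $M_j$ is diffeomorphic to $X$ is not recursive.
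\end{enumerate}
In particular, there is no algorithm that, given a smooth four-manifold homeomorphic to $X$, decides whether it is diffeomorphic to $X$.
\end{theorem}

\begin{proof}
Take the manifolds just defined. The sequence is computable by Proposition~\ref{prop:words} and Lemma~\ref{lem:computable}. Lemmas~\ref{lem:homeo} and~\ref{lem:symp} give (a), and show that $X$ is symplectic. Its fundamental group is the residually finite group \eqref{eq:pi1}.

Let $\mathcal S$ be the set of $k$ for which $M_{2k}$ and $M_{2k+1}$ are both diffeomorphic to $X$.

If $k\in\cA$, then $\gamma_k$ is in the $H$-orbit of $c$, by Lemma~\ref{lem:curves}(a). Lemma~\ref{lem:move} then shows that $k\in\mathcal S$.

If $k\in\cB$, compose the homomorphism of Lemma~\ref{lem:curves}(b) with
\[
\id\rtimes\hol:\ \pi_1(Z)=\pi_1(\Sigma)\rtimes\pi_1(S)\longrightarrow\pi_1(\Sigma)\rtimes H.
\]
The composite kills $o$, $a_1$ and $a_2$, so it descends to $\pi_1(X_0)$. Its image is a finite quotient of $\pi_1(X_0)$ in which $c$ is trivial and $\gamma_k$ is not. By Proposition~\ref{prop:convex}, the manifolds $X$, $M_{2k}$ and $M_{2k+1}$ are not all diffeomorphic. Hence $k\notin\mathcal S$.

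Thus $\mathcal S$ contains $\cA$ and is disjoint from $\cB$, so it is not recursive. If the set in (b) were recursive, then $\mathcal S$ would be recursive as well.
\end{proof}

Call a sequence of diffeomorphism invariants $\mathcal I_1,\mathcal I_2,\dots$, with values in $\N$, \emph{computable} if a single algorithm produces $\mathcal I_l(M)$ from $l$ and a triangulation of $M$. For the next statement, the invariants need only be defined on manifolds homeomorphic to $X$.

\begin{corollary}\label{cor:invisible}
For every computable sequence of invariants, there are infinitely many pairwise non-diffeomorphic symplectic four-manifolds $M$ that are homeomorphic to $X$ and satisfy $\mathcal I_l(M)=\mathcal I_l(X)$ for all $l$.
\end{corollary}

\begin{proof}
Let $\cC$ be the set of $j$ such that $\mathcal I_l(M_j)\ne\mathcal I_l(X)$ for some $l$. It is recursively enumerable, and $M_j$ is not diffeomorphic to $X$ when $j\in\cC$. Suppose that the $M_j$ with $j\notin\cC$ represent only finitely many diffeomorphism types. Fix a triangulated model for each type, and record which model, if any, is diffeomorphic to $X$.

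Given $j$, enumerate $\cC$, and at the same time search for a sequence of Pachner moves from $M_j$ to one of the models. By Pachner's theorem \cite{Pachner}, either $j$ appears in the enumeration or the search succeeds. In both cases we learn whether $M_j$ is diffeomorphic to $X$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The same argument applies to any recursively enumerable set $\cC$ of indices of exotic manifolds. For example, if ZFC is consistent, we can take the set of $j$ for which ZFC proves that the triangulations of $M_j$ and $X$ are not PL homeomorphic. We conclude that infinitely many exotic copies of $X$ have triangulations whose exoticness cannot be proved in ZFC.
\end{remark}

\begin{remark}
The word problem in $\pi_1(X)$ is solvable, since the group is finitely presented and residually finite. Its conjugacy problem is not: $\gamma_k$ is conjugate to $c$ for $k\in\cA$, and is not for $k\in\cB$. This does not by itself give Theorem~\ref{thm:main}, because the $M_j$ are all homeomorphic. The knot surgeries serve to mark two conjugacy classes in a way that the smooth structure detects and the topological structure does not.
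\end{remark}

\section{An example}
\label{sec:example}

The construction of Sections~\ref{sec:surface} and~\ref{sec:family} can be applied to any finite presentation. Take $G=\langle x\mid x^2\rangle$ and $w_k=x^k$. Then $\Sigma$ has genus $5$ and $S$ has genus $4$. The manifolds $X(\gamma,\delta)$ have Euler characteristic $(-8)(-6)+24=72$ and signature $-16$. The group $H$ consists of the pairs $(x^a,x^b)$ with $a\equiv b\pmod 2$.

For even $k$, Lemma~\ref{lem:move} shows that $X(c,\gamma_k)$ and $X(\gamma_k,\gamma_k)$ are diffeomorphic to $X(c,c)$.

For odd $k$, take $Q_0=\Z/2$ in the proof of Lemma~\ref{lem:curves}. We obtain a surjection $\rho$ from $\pi_1(X_0)$ onto $Q=D\rtimes Q_0$, the dihedral group of order $8$. The element $\rho(c)$ is trivial and $\rho(\gamma_k)$ has order $2$. In the corresponding cover, a torus $c\times a_i$ has eight lifts, and a torus $\gamma_k\times a_i$ has four. Proposition~\ref{prop:convex} gives
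\[
I_Q\bigl(X(c,c)\bigr)+I_Q\bigl(X(\gamma_k,\gamma_k)\bigr)-2I_Q\bigl(X(c,\gamma_k)\bigr)\ \geq\ 32\kappa^2>0.
\]
So at least one of $X(c,\gamma_k)$ and $X(\gamma_k,\gamma_k)$ is an exotic copy of $X(c,c)$.

\begin{thebibliography}{99}

\bibitem{BMV} O. Bogopolski, A. Martino and E. Ventura, \emph{Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2003--2036.

\bibitem{BHP} W. W. Boone, W. Haken and V. Po\'enaru, \emph{On recursively unsolvable problems in topology and their classification}, in Contributions to Mathematical Logic (Hannover, 1966), North-Holland, 1968, 37--74.

\bibitem{FSknots} R. Fintushel and R. J. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem{FScovers} R. Fintushel and R. J. Stern, \emph{Nondiffeomorphic symplectic $4$-manifolds with the same Seiberg--Witten invariants}, Geom. Topol. Monogr. \textbf{2} (1999), 103--111.

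\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Math. Series 39, Princeton University Press, 1990.

\bibitem{FHK} S. Friedl, T. Hirsch and M. Kegel, \emph{The unsolvability of the homeomorphism problem}, arXiv:2603.23630.

\bibitem{Gompf} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. (2) \textbf{142} (1995), 527--595.

\bibitem{Gurevich} Yu. Gurevich, \emph{The word problem for certain classes of semigroups}, Algebra i Logika \textbf{5} (1966), 25--35.

\bibitem{KLR} M. Kegel, S. Y. Li and Q. Ren, \emph{Small undecidable groups and unrecognizable $4$-manifolds}, arXiv:2609.10461.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

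\bibitem{LT} E. Liberman and M. Teicher, \emph{The Hurwitz equivalence problem is undecidable}, preprint, 2005.

\bibitem{LMW} R. Lipshitz, C. Manolescu and J. Wang, \emph{Combinatorial cobordism maps in hat Heegaard Floer theory}, Duke Math. J. \textbf{145} (2008), 207--247.

\bibitem{MOT} C. Manolescu, P. Ozsv\'ath and D. Thurston, \emph{Grid diagrams and Heegaard Floer invariants}, Ann. of Math. (2) \textbf{201} (2025), 1--78.

\bibitem{Markov} A. A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958), 218--220.

\bibitem{MT} G. Meng and C. H. Taubes, \emph{$\underline{SW}=$ Milnor torsion}, Math. Res. Lett. \textbf{3} (1996), 661--674.

\bibitem{Mihailova} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{Miller} C. F. Miller III, \emph{On group-theoretic decision problems and their classification}, Ann. of Math. Studies 68, Princeton University Press, 1971.

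\bibitem{Minsky} M. L. Minsky, \emph{Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines}, Ann. of Math. (2) \textbf{74} (1961), 437--455.

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. \textbf{202} (2006), 326--400.

\bibitem{Pachner} U. Pachner, \emph{P.L. homeomorphic manifolds are equivalent by elementary shellings}, European J. Combin. \textbf{12} (1991), 129--145.

\bibitem{SarkarWang} S. Sarkar and J. Wang, \emph{An algorithm for computing some Heegaard Floer homologies}, Ann. of Math. (2) \textbf{171} (2010), 1213--1236.

\bibitem{Slobodskoi} A. M. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika \textbf{20} (1981), 207--230.

\bibitem{Taubes1} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

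\bibitem{Taubes2} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\bibitem{Taubes3} C. H. Taubes, \emph{The Seiberg--Witten invariants and $4$-manifolds with essential tori}, Geom. Topol. \textbf{5} (2001), 441--519.

\bibitem{TwoRel} \emph{Undecidability in two-relator presentations and four-manifolds}, arXiv:2612.23192.

\end{thebibliography}

\end{document}
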